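\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\title{Mixing times of transient random walks in random environments\\
on the torus, and a Brox limit in dimension two}
\author{Claude}
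\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}{\small {\bf Abstract:}
We determine how the lazy random walk in a uniformly elliptic i.i.d.\ environment mixes on
$(\Z/n\Z)^d$, $d\ge2$. The results hold for every law satisfying Sznitman's condition (T), and hence, by
recent work, for every directionally transient law. The mixing time is of order $n^2$ and there is
no cutoff. We identify the limits of the distance to equilibrium and of the stationary distribution.
They are those of Brownian motion if $d\ge3$, or if $d=2$ and the velocity has irrational slope.
If $d=2$ and the slope is rational, they are those of a diffusion with white noise drift. In that
case, unless the local drift is always parallel to the velocity, the rescaled mixing time stays random
and the stationary distribution is not asymptotically uniform, although the walk on $\Z^2$ satisfies
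a quenched invariance principle.}
\end{quote}
\begin{quote}{\small {\bf Key words:} random walk in random environment, mixing time, cutoff,
homogenization, Brox diffusion.\\
{\bf 2020 Mathematics Subject Classification:} 60K37, 60J10, 60F17.}
\end{quote}

\section{Introduction and statements of the results}

Fix $d\ge2$. An environment is a family $\omega=(\omega_x)_{x\in\Z^d}$ of i.i.d.\ probability vectors
on the $2d$ unit vectors. Its law and expectation are denoted by $\bP$ and $\bE$. The lazy random walk
in random environment (RWRE) is the Markov chain with $X_0=x$ and
\[
P^x_\omega[X_{t+1}=y+e\mid X_t=y]=\tfrac12\omega_y(e),\qquad P^x_\omega[X_{t+1}=y\mid X_t=y]=\tfrac12 .
\]
We omit the superscript when $x=0$, and write $\mathbb P=\bE P_\omega$ and $\mathbb E$ for the annealed
law and expectation. The local drift at the origin is $b=\frac12\sum_e\omega_0(e)e$.

Let $\omega^n$ be the periodic extension of the restriction of $\omega$ to $\{0,\dots,n-1\}^d$. Reduced
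modulo $n$, the walk in $\omega^n$ is an irreducible aperiodic chain on $(\Z/n\Z)^d$. In general it is not
reversible, and its stationary distribution $\pi_n$ is a non-local function of the environment.

\begin{defi}
Let $d_n(t)=\max_x\|P^x_{\omega^n}(X_t\bmod n\in\cdot)-\pi_n\|_{TV}$ and
$\tmix(n,\eps)=\min\{t:d_n(t)\le\eps\}$. There is a \emph{cutoff} if
$\tmix(n,\eps)/\tmix(n,1-\eps)\to1$ for all $\eps\in(0,1)$. We denote by $\bar\pi_n$ the image of $\pi_n$
in $\T=\R^d/\Z^d$ under $x\mapsto x/n$.
\end{defi}

\noindent Two assumptions are in force in the whole paper.\\[4pt]
\textbf{Assumption 1.} There is $c>0$ such that $\omega_0(e)\ge c$ for all $e$, $\bP$-a.s.\\
\textbf{Assumption 2.} Condition (T) of \cite{Sz} holds: for all $l$ in a non-empty open set of directions
and all $r>0$, the annealed probability to reach $\{x\cdot l\le-rL\}$ before $\{x\cdot l\ge L\}$ decays
exponentially in $L$.

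\begin{rmk}
\textbf{1)} By the preprints \cite{OAI} and \cite[Corollary 5]{RRSW}, under Assumption 1 condition (T) is
equivalent to transience in some direction. Our proofs do not use this equivalence.\\
\textbf{2)} By \cite{Sz}, $X_t/t\to v\ne0$ almost surely, and under $\mathbb P$ the vector $(X_t-tv)/\sqrt t$
converges in law to a centred Gaussian vector $\cN$ with non-degenerate covariance $\Sigma$.
\end{rmk}

We speak of the \emph{rational case} if $d=2$ and $k\cdot v=0$ for some $k\in\Z^2\setminus\{0\}$.
Outside this case the walk mixes like Brownian motion. Integer parts of times are omitted.

\begin{thm}\label{T1}
Suppose that we are not in the rational case. Let $d_\infty(t)$ be the total variation distance between
the law of $\sqrt t\,\cN\bmod\Z^d$ and Lebesgue measure on $\T$, and let $t_\infty(\eps)$ solve
$d_\infty(t)=\eps$. Then for all $t>0$ and $\eps\in(0,1)$,
\[
d_n(tn^2)\to d_\infty(t),\qquad n^{-2}\tmix(n,\eps)\to t_\infty(\eps),\qquad
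\bar\pi_n\to\mathrm{Leb}\ \text{ weakly.}
\]
The convergence is $\bP$-almost sure if $d\ge3$, and in $\bP$-probability if $d=2$.
\end{thm}

In the rational case the walk circles the torus along a closed line, and so it meets the same sites again and
again. The transversal drift, averaged over one such line, has order $n^{-1/2}$. Summing over $n$ parallel
lines gives a potential of order one. The strength of this effect is measured by the following matrix,
which is defined in the i.i.d.\ environment on $\Z^2$.

\begin{thm}\label{T2}
Let $d=2$. The limit
\[
\Gamma=\lim_{t\to\infty}\frac1{t^2}\sum_{z\in\Z^2}\Cov_{\bP}\big(E^0_\omega X_t,\,E^z_\omega X_t\big)
\]
exists and is symmetric and positive semidefinite. For $u\in\R^2$ we have $u\cdot\Gamma u=0$ if and only if
$u\cdot b$ is $\bP$-a.s.\ constant.
\end{thm}

In the rational case choose $k$ primitive and set
\begin{equation}\label{kw}
q=|k|,\qquad w=k/q,\qquad \sigma^2=w\cdot\Sigma w,\qquad u_\perp=w\cdot u\quad(u\in\R^2).
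\end{equation}
For $x\in\T$ the coordinate $x_\perp$ is defined modulo $1/q$. Let $W$ be a planar Brownian motion on
$[0,1/q]$ with covariance matrix $\Gamma/q$, extended to $\R$ with periodic increments, and let
$U=2W_\perp/\sigma^2$. The limiting process has the formal generator
\[
\tfrac12\nabla\cdot\Sigma\nabla+W'(x_\perp)\cdot\nabla\qquad\text{on }\T .
\]
Its transversal coordinate is Brox's diffusion \cite{Br} on a circle. We define the process through harmonic
coordinates. By Lemma \ref{cell} there is a unique pair, consisting of a continuous $1/q$-periodic function
$p:\R\to\R^2$ of mean zero and a vector $c_\infty\in\R^2$, such that
\begin{equation}\label{limcell}
e^{U(y)}p(y)=p(0)+\frac2{\sigma^2}\Big(c_\infty\int_0^ye^{U(u)}du-\int_0^ye^{U}\circ dW\Big),
\qquad0\le y\le1/q .
\end{equation}
The last integral is a Stratonovich integral. Moreover $1+p_\perp>0$, so that
$\varphi(x)=x+\int_0^{x_\perp}p$ is a $C^1$-diffeomorphism of $\R^2$ and of $\T$. The \emph{limit diffusion}
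is the image under $\varphi^{-1}$ of the diffusion with constant drift $c_\infty$ and covariance
$(\nabla\varphi\,\Sigma\,\nabla\varphi^T)\circ\varphi^{-1}$. This covariance is continuous and uniformly
elliptic, so the martingale problem is well posed \cite[Theorem 7.2.1]{SV}.

\begin{thm}\label{T3}
In the rational case the limit diffusion has, given $W$, a unique invariant probability measure $\pi$. Its
density is proportional to
\begin{equation}\label{dens}
\int_{x_\perp}^{x_\perp+1/q}e^{U(x_\perp)-U(u)}\,du .
\end{equation}
Let $d_\infty(t)$ be the worst-case total variation distance of the limit diffusion to $\pi$ at time $t$, and
let $t_\infty(\eps)$ solve $d_\infty(t)=\eps$. Then
\[
d_n(tn^2)\to d_\infty(t),\qquad n^{-2}\tmix(n,\eps)\to t_\infty(\eps),\qquad\bar\pi_n\to\pi
\]
in distribution, jointly for finitely many $t>0$ and $\eps\in(0,1)$. If $b$ is not a.s.\ parallel to $v$,
then $\pi$ is a.s.\ not uniform and the random variable $t_\infty(1/4)$ is unbounded.
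\end{thm}

\begin{cor}\label{C1}
For every $d\ge2$ the variables $\tmix(n,\eps)/n^2$ are tight in $(0,\infty)$, and for $\bP$-almost every
$\omega$ there is no cutoff. The measures $\bar\pi_n$ fail to converge in probability to Lebesgue measure
if and only if we are in the rational case and $b$ is not a.s.\ parallel to $v$.
\end{cor}

The rational case includes every planar law that satisfies our assumptions and is invariant under a lattice
reflection. For example, let $\omega_0(e_1)=\frac12$ and $\omega_0(-e_1)=\frac16$, and let
$(\omega_0(e_2),\omega_0(-e_2))$ be $(\frac14,\frac1{12})$ or $(\frac1{12},\frac14)$ with equal probability.
Every site pushes the walk to the right, and still the walk on the torus does not homogenize.

Gantert and Kochler \cite{GK} studied the mixing of transient RWRE on a segment. They found a cutoff at a
linear time in the ballistic regime, and a mixing time $n^{1/\kappa+o(1)}$ without cutoff when the trapping
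exponent $\kappa$ is less than one. General birth-and-death chains are treated in \cite{DLP}, and exclusion
processes in one-dimensional environments in \cite{Sc,LY}. All these chains are reversible with an explicit
stationary law. We are not aware of an earlier determination of the mixing time of ballistic RWRE on a torus
of dimension $d\ge2$. Reflecting boundaries and laws without directional transience are not considered here.

On $\Z^d$, the quenched invariance principle is due to Rassoul-Agha and Sepp\"al\"ainen \cite{RS} and to
Berger and Zeitouni \cite{BZ}. Local estimates are proved in \cite{Be,BCR} for $d\ge4$ and in \cite{Pe} for
$d=2,3$. Such results describe the walk on the torus for a time of order $n$, whereas mixing requires of
order $n$ turns around it. Fluctuations of size $t^{1/4}$ of the quenched mean were identified in directed
planar models in \cite{BRS,J}. Sinai's behaviour on a strip of fixed width was proved in \cite{BG}.

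Several of our tools are adaptations of known ones. Bounding quenched fluctuations by intersections goes back
to \cite{BS}, and Lemmas \ref{inter} and \ref{conc} are variants of estimates in \cite{RS,BZ,Be}. Comparison
with Gaussian kernels on successive scales is the method of \cite{BK,SZe}, and deducing regularity from
homogenization is an idea of \cite{AL}. The main new step is the construction of almost harmonic coordinates
on the torus. In dimension two the terms of second order in the disorder have exactly the critical size
$1/n$, and we have to show that they cancel.

Section \ref{S2} collects consequences of the regeneration structure. Section \ref{S3} treats the transition
kernel for times up to $n/10$, and Section \ref{S4} proves Theorem \ref{T2}. The coordinates are constructed
in Section \ref{S5}. Theorems \ref{T1} and \ref{T3} and Corollary \ref{C1} are proved in Section \ref{S6}.

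\section{Preliminaries}\label{S2}

We may assume $v\cdot e_1>0$, and we call $x\cdot e_1$ the level of $x$. A time $\tau\ge1$ is a regeneration
time if $X_s\cdot e_1<X_\tau\cdot e_1\le X_u\cdot e_1$ for all $s<\tau\le u$. We use the following facts from
\cite{SZ} and \cite[Theorems 1.1, 3.4 and 3.6]{Sz}. They pass to the lazy walk by inserting geometric
holding times.

Under $\mathbb P$ there are infinitely many regeneration times $\tau_1<\tau_2<\cdots$. The pieces of the path
between them are i.i.d.\ and independent of the initial piece, and all durations have finite moments of all
orders. The event $\mathcal E$ that the walk never goes below its initial level has positive probability, and
under $\mathbb P(\cdot\mid\mathcal E)$ the whole path is a concatenation of these i.i.d.\ pieces. With
$\bar\tau=\mathbb E(\tau_2-\tau_1)$, the increments of $S_j=X_{\tau_j}-\tau_jv$ are centred and have covariance
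$\bar\tau\Sigma$. By ellipticity, any finite path within one level, followed by a step $e_1$, is a possible piece.

\begin{lem}\label{ann}
Let $p<\infty$ and $\eps>0$.
\begin{enumerate}
\item[(a)] $\|\max_{s\le t}|X_s-sv|\|_{L^p(\mathbb P)}\le C\sqrt t$.
\item[(b)] $\mathbb EX_t-tv$ converges as $t\to\infty$.
\item[(c)] If $|\nabla^jf|\le t^{-j/2}$ for $j=1,2,3$, then
$|\mathbb Ef(X_t)-Ef(tv+\sqrt t\,\cN)|\le Ct^{-1/4+\eps}$.
\end{enumerate}
\end{lem}
\begin{proof}
The longest of the first $t$ pieces has duration $O(t^\eps)$ in every $L^p$. Hence (a) follows from
Burkholder's inequality for $(S_j)$. Let $\nu=\min\{j:\tau_j\ge t\}$. Wald's identity gives
$\mathbb ES_\nu=\mathbb ES_1$, and $\mathbb E[S_\nu-(X_t-tv)]$ converges by the aperiodic renewal theorem.
This proves (b). Except with probability $O(t^{-A})$ for every $A$, the index $\nu$ is within
$t^{1/2+\eps}$ of $j=\lceil t/\bar\tau\rceil$. Thus $X_t-tv=S_j-S_1+O(t^{1/4+\eps})$ in $L^1$. Lindeberg's
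replacement argument, applied to $S_j-S_1$, gives (c).
\end{proof}

From now on, $\alpha=1/4$ if $d=2$ and $\alpha=0$ if $d\ge3$.

\begin{lem}\label{inter}
Let $I_t$ be the number of sites visited up to time $t$ by both of two walks which start at $0$ and are
independent given $\omega$. Under the annealed law, $\|I_t\|_p\le Ct^{2\alpha+\eps}$ for all $p<\infty$ and
$\eps>0$.
\end{lem}
\begin{proof}
Stop both walks at level $L=t+1$. For $0\le k<L$, say that the trial at level $k$ succeeds if neither walk goes
below level $k$ after reaching it, and the paths have no common site at the levels $k+1,\dots,L-1$. We claim
that, given both paths up to their first visits to level $k$, this has probability at least
$ct^{-2\alpha-C\eps}$.

The environment at levels $\ge k$ is independent of the conditioning. By ellipticity, with probability bounded
below, the walks move within level $k$ until their distance exceeds a large constant $h_1$, and then step to
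level $k+1$. The annealed probability of two disjoint paths is the product of their annealed probabilities.
We may therefore continue with two independent annealed walks, each conditioned on $\mathcal E$.

Their common regeneration levels are the intersection of two independent aperiodic renewal processes, so the
gaps have all moments \cite[Chapter II]{Li}. Cut both paths at these levels. Let $\zeta_j\in\Z^{d-1}$ be the
difference of the two positions at the $j$th cut, and $R_j$ the total duration of the $j$th pair of blocks.
The pairs $(\zeta_j-\zeta_{j-1},R_j)$ are i.i.d.\ with all moments. The increments of $\zeta$ are symmetric,
non-degenerate and bounded by $R_j$. Kill $\zeta$ at the first $j$ with $R_j\ge|\zeta_{j-1}|/2$. Before this
happens the paths are disjoint.

Let $|\cdot|_\circ$ be the Euclidean norm in which the increments have unit covariance. Put $\gamma=1+\eps$
if $d=2$ and $\gamma=\eps$ if $d\ge3$. The corresponding Laplacian of $|x|_\circ^\gamma$ is
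$\gamma(\gamma+d-3)|x|_\circ^{\gamma-2}>0$. By Taylor's formula, $|\zeta_j|_\circ^\gamma$, set to zero after
killing, is a submartingale as long as $|\zeta_j|_\circ$ exceeds some constant $h_0$. If $h_1$ is large,
optional stopping shows that $|\zeta|_\circ$ reaches $H=L^{1/2+\eps}$ before killing with probability at least
$cH^{-\gamma}$. From there $\zeta$ survives $L$ more steps with probability at least $1/2$ for large $L$, by
Kolmogorov's inequality. The claim follows.

Make a first trial at level $0$. After each failure, make a new trial at the first level $k$ for which the
failure is visible from the two paths stopped at $k$. The number of trials has a geometric tail with parameter
$ct^{-2\alpha-C\eps}$. Let $R$ be the longest duration of the first $L+1$ pieces of either walk. A common site
at level $j$ is visible at level $(j+R+1)\wedge L$, so each trial accounts for at most $R+2$ levels with a common
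site. A walk visits at most $R$ sites at any one level, and at most $R$ sites at negative levels. Since
$\|R\|_p\le Ct^\eps$, the lemma follows.
\end{proof}

\begin{lem}\label{conc}
For all $p<\infty$ and $\eps>0$, and every deterministic $1$-Lipschitz function $f$,
\[
\|E_\omega f(X_t)-\mathbb Ef(X_t)\|_{L^p(\bP)}\le Ct^{\alpha+\eps}.
\]
\end{lem}
\begin{proof}
Assume $f(0)=0$. Order the sites of $[-t,t]^d$ lexicographically, starting with the level. Let $\mathcal F_z$ and
$\mathcal F_{z-}$ be generated by the environment at the sites up to $z$, with and without $z$. Let
$\Delta_z$ be the corresponding martingale increments of $Y=E_\omega f(X_t)$.

Put $R=\lceil t^\eps\rceil$, and let $\mathcal G_z\supset\mathcal F_z$ be generated by the environment at levels
below $z\cdot e_1+R$. Let $T_z$ be the hitting time of $z$ and $H(z)=P_\omega(T_z\le t)$. Let $h_s$ be the
quenched probability that $T_z=s$ and that the walk stays below level $z\cdot e_1+R$ until time $s$. Then
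\[
Y=E_\omega[f(X_t);T_z>t]+\sum_{s\le t}h_s\,E^z_\omega f(X_{t-s})+r_z .
\]
The remainder $r_z$ comes from paths that backtrack by $R$ levels, so all its $L^p$ norms are $O(t^{-A})$
for every $A$.

For the walk from $z$, let $\tau$ be the first regeneration time at a level $\ge z\cdot e_1+R$. Then
$\tau\le\tau_R$, and the path $\tilde X_u=X_{\tau+u}-X_\tau$ is independent of $\mathcal G_z$. Also
$|X_u-z-\tilde X_u|\le2\tau$. Hence $\bE[E^z_\omega f(X_u)\mid\mathcal G_z]$ differs from a deterministic number
by at most $2\bE[E_\omega^z\tau_R\mid\mathcal G_z]$. This is at most $R^2$, except with probability $O(t^{-A})$.
The first term in $Y$ and the $\mathcal G_z$-measurable weights $h_s$ do not depend on $\omega_z$. Therefore,
up to an error $O(t^{-A})$ in $L^p$,
\[
\Delta_z^2\le CR^4\big(\bE[H(z)^2\mid\mathcal F_z]+\bE[H(z)^2\mid\mathcal F_{z-}]\big).
\]
Burkholder's inequality and the dual form of Doob's inequality give
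\[
\|Y-\bE Y\|_{2p}^2\le CR^4\Big\|\sum_zH(z)^2\Big\|_p+C .
\]
The sum is the quenched expectation of $I_t$, so Lemma \ref{inter} completes the proof.
\end{proof}

\begin{lem}\label{dep}
Let $Y(x)$ be centred variables with $|Y(x)|\le1$, where $Y(x)$ depends on the environment in a set $S(x)$.
Let $\mu$ be a probability measure with $\mu\{x':S(x')\cap S(x)\neq\emptyset\}\le\vartheta$ for all $x$. Then
$\|\int Y\,d\mu\|_p\le C_p\sqrt\vartheta$.
\end{lem}
\begin{proof}
Expand the $2j$th moment. A tuple contributes only if each of its sets meets another one. The intersection
graph then has a spanning forest with at least $j$ edges. Such tuples have measure at most $C_j\vartheta^j$.
\end{proof}

\section{Transition kernel: Gaussian approximation and regularity}\label{S3}

Unless stated otherwise, we now work in the environment $\omega^n$, with the walk lifted to $\Z^d$. An event is
\emph{negligible} if its probability is $O(n^{-A})$ for every $A$. We write $Y\prec a$, or $Y=O_\prec(a)$, if
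$\{|Y|>n^\eps a\}$ is negligible for every $\eps>0$. A quantity is negligible if it is $\prec n^{-A}$ for every
$A$. These relations are uniform in the parameters, and so they survive maxima over polynomially many times
and sites. In operator bounds the exceptional event does not depend on the test function.

For $f$ defined on $\R^d$, let $\|f\|$ be the supremum norm and
$[f]_\beta=\sup_{x,y}|f(x)-f(y)|/(1+|x-y|)^\beta$. Put $K_0=\Id$ and
\[
K_tf(x)=E_{\omega^n}^{\lfloor x\rfloor}f(X_t)\quad(t\ge1),\qquad G_tf(x)=Ef(x+tv+\sqrt t\,\cN),\qquad
\xi_t=K_t-G_t .
\]
Both $K$ and $G$ are semigroups. Let $D_t=\xi_t\,\id$, where $\id(x)=x$. At lattice points
$D_t(x)=E^x_{\omega^n}X_t-x-tv$. We have
\begin{equation}\label{cocycle}
\xi_{s+t}=K_s\xi_t+\xi_sG_t,\qquad D_{s+t}=D_s+K_sD_t .
\end{equation}

Let $t\le n/10$ and $\eps>0$. By Lemma \ref{ann}(a), the quenched probability that
$|X_s-x-sv|>n^\eps\sqrt t$ for some $s\le t$ is negligible, uniformly in the starting point $x$. We refer to
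the following two consequences as \emph{locality}. First, up to a negligible error, $K_t(x,\cdot)$ is
determined by the environment in this tube. Second, if $f$ is polynomially bounded in $n$ and in the distance
to $x$, then in a bound on $\xi_tf(x)$ the seminorm of $f$ may be computed on the ball of radius
$n^\eps\sqrt t$ around $x+tv$. Indeed, $f$ can be extended from this ball without increasing the seminorm.

\begin{lem}\label{gauss}
For $z\in\Z^d$ and $1\le t\le n/10$ let
\[
e_t(z)=\sup_{\lfloor x\rfloor=z}\int\Big(1+\frac{|y-x-2tv|^2}t\Big)\,|\xi_tG_t|(x,dy).
\]
Then $\|e_t(z)\|_{L^p(\bP)}\le Ct^{-1/4+\eps}$ for all $p<\infty$ and $\eps>0$. Moreover,
\begin{equation}\label{sup}
\|D_t\|\prec t^\alpha,\qquad\|\xi_tf\|\prec t^{1/4}[f]_1,\qquad\|\xi_tf\|\prec[f]_{1/2}.
\end{equation}
\end{lem}
\begin{proof}
Up to time $n/10$ the walk sees an i.i.d.\ environment, so the bound on $D_t$ follows from Lemmas \ref{conc}
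and \ref{ann}(b). The density of $\xi_tG_t(0,\cdot)$ at $y$ is $\xi_tf_y(0)$, where $f_y$ is a Gaussian density
with $|\nabla^jf_y|\le Ct^{-(d+j)/2}$. By Lemmas \ref{conc} and \ref{ann}(c), its $L^p$ norm is at most
$Ct^{-d/2-1/4+\eps}$. Integrate this over $|y-2tv|\le t^{1/2+\eps}$, and use Lemma \ref{ann}(a) for the other
$y$. Moving $x$ within its unit cell costs $O(t^{-1/2})$. This proves the bound on $e_t$.

Choose $0=t_0<t_1=1<\dots<t_N=t$ with $t_j=\lceil t_{j+1}/2\rceil$ for $j\ge1$, and put $u_j=t_{j+1}-t_j$.
Telescoping in the two possible orders gives
\begin{equation}\label{tele}
\xi_t=\sum_{j<N}K_{t-t_{j+1}}\,\xi_{u_j}G_{t_j}=\sum_{j<N}K_{t_j}\,\xi_{u_j}G_{t-t_{j+1}}.
\end{equation}
For $j\ge1$ we have $u_j\le t_j$, and $\xi_{u_j}G_{u_j}$ annihilates constants. Hence
$\|\xi_{u_j}G_{t_j}f\|\le C\|e_{u_j}\|u_j^{\beta/2}[f]_\beta$. Also $\|\xi_1f\|\le C[f]_\beta$. Summing with
$\beta=1$ and $\beta=1/2$ gives \eqref{sup}.
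\end{proof}

The next lemma holds in any fixed environment.

\begin{lem}\label{couple}
Let $\rho:\Z^d\times\Z^d\to\{0\}\cup[1,\infty)$, $\beta\in(0,1]$ and $\theta<1$. Suppose that whenever
$0<C_0\rho(x,y)^2\le t$ there are a time $u\le C_0\rho(x,y)^2$ and a coupling of the walks from $x$ and $y$ with
$E\rho(X_u,X_u')^\beta\le\theta\rho(x,y)^\beta$. Then the walks from any $x,y$ can be coupled so that $\rho$
vanishes at some time before $t$, except with probability $C(\rho(x,y)^2/t)^{\beta/2}$. Here $C$ depends only
on $C_0$ and $\theta$.
\end{lem}
\begin{proof}
Concatenate the couplings, and let $\rho_0,\rho_1,\dots$ be the successive values of $\rho$. Stop when
$\rho_j=0$ or $C_0\rho_j^2>t$. Then $E\sum_j\rho_j^\beta\le\rho_0^\beta/(1-\theta)$. In case of failure
$C_0\sum_j\rho_j^2\ge t$, and hence $\sum_j\rho_j^\beta\ge(t/C_0)^{\beta/2}$. Apply Markov's inequality.
\end{proof}

\begin{lem}\label{reg}
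For $1\le t\le n/10$,
\begin{gather}
[K_tf]_1\prec t^{-1/2}\|f\|,\qquad[K_tf]_1\prec[f]_1,\label{lip}\\
[\xi_tf]_{1/2}\prec[f]_1,\qquad[\xi_tf]_{1/2}\prec t^{-1/4}[f]_{1/2}.\label{hol}
\end{gather}
In particular $[D_t]_{1/2}\prec1$.
\end{lem}
\begin{proof}
\emph{Step 1: approximation down to a bounded scale.} Fix $\eps\in(0,1/2]$ and let $T=\lceil n^\eps\rceil$. We show
that there is a constant $r_0$ such that, outside a negligible event, the operator norm on bounded functions
satisfies
\begin{equation}\label{lossless}
\|\xi_tG_r\|\le100\,r^{-1/8}\qquad\text{for integers }r_0\le r\le T^{1/10},\quad T\le t\le n/10 .
\end{equation}
Let $a(r)$ be the maximum of $\|\xi_tG_r\|$ over $T-r\le t\le n/10$. Since
$[G_rf]_{1/2}\le Cr^{-1/4}\|f\|$, \eqref{sup} gives $a(r)\le r^{-1/8}$ for $T^{1/10}<r\le T^{1/5}$.

For smaller $r$, let $\mathcal B$ be the union of the unit cells on which $e_r>r^{-1/8}$. Let $\mathcal B'$ be
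the $Cr$-neighbourhood of $\mathcal B+r^2v$, with $C$ so large that $1_{\mathcal B}\le2G_{r^2}1_{\mathcal B'}$.
The field $1_{\mathcal B'}$ has range of dependence $O(r)$. By Lemma \ref{gauss} its mean is at most $1/(2r)$
for $r\ge r_0$. For $T/2\le s\le n$, Lemma \ref{dep} bounds the fluctuation of $G_s1_{\mathcal B'}$ by
$O_\prec((r/\sqrt T)^{d/2})$. Hence $\|G_s1_{\mathcal B'}\|\le1/r$ outside a negligible event. (Here and below,
the supremum of a smoothed field is reduced to a maximum over a fine grid.) From
$\xi_tG_r=K_{t-r}\xi_rG_r+\xi_{t-r}G_{2r}$ we obtain
\[
a(r)\le r^{-1/8}+2\max_t\|K_{t-r}1_{\mathcal B}\|+a(2r)\le r^{-1/8}+4a(r^2)+4/r+a(2r).
\]
If $r_0$ is large, downward induction on $r$ gives $a(r)\le100\,r^{-1/8}$.

\emph{Step 2: a H\"older estimate.} Fix $r\ge r_0$ with $100\,r^{-1/8}\le1/8$. Let
$\rho(x,y)=\max(|x-y|,\sqrt T)$ for $x\ne y$, and $\rho(x,x)=0$. Take $u=\lceil C\rho(x,y)^2\rceil$ with $C$
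large, and suppose $u\le n/10$. By \eqref{lossless}, $K_uG_r(x,\cdot)$ and $K_uG_r(y,\cdot)$ are within $1/4$
in total variation. So the walks can be coupled to be within a bounded distance at time $u$, with probability
at least $1/2$. By laziness and ellipticity they coincide after boundedly many further steps, with total
probability at least some $c_0>0$. Since $\|e_u\|\le1$, their mean square distance is at most $C\rho(x,y)^2$.
H\"older's inequality gives
\[
E\rho(X,X')^\beta\le(1-c_0)^{1-\beta/2}C^{\beta/2}\rho(x,y)^\beta .
\]
The factor is less than one for some $\beta\in(0,1/2]$ that does not depend on $\eps$. As $\eps$ is arbitrary,
Lemma \ref{couple} yields $[K_tf]_\beta\prec t^{-\beta/2}\|f\|$.

\emph{Step 3: the Lipschitz estimate.} Let $A(t)$ and $\Lambda(t)$ be the best constants in
$[K_tf]_1\le A(t)\|f\|$ and $\max_{0\le s\le t}[K_sf]_1\le\Lambda(t)[f]_1$. Fix an integer $N\ge1/\beta$ and
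let $u=\lfloor t/2N\rfloor$. Bounded $t$ need no argument. By Step 2 and \eqref{sup},
$\|\xi_uK_u\|\prec u^{-\beta/2}$. Iterating $K_{2u}=G_uK_u+\xi_uK_u$ gives
\[
K_t=\sum_{j<N}K_{t-2(j+1)u}\,G_uK_u(\xi_uK_u)^j+K_{t-2Nu}(\xi_uK_u)^N .
\]
Thus $A(t)\prec\Lambda(t)t^{-1/2}$. Now let $r=\lceil\sqrt t\rceil$. For $r<s\le t$ write
$K_s=K_rG_{s-r}+K_r\xi_{s-r}$. This shows $\Lambda(t)\prec\Lambda(r)+A(r)t^{1/4}\prec\Lambda(r)$. We iterate a
bounded but arbitrarily large number of times and use the trivial bound $\Lambda(r)\le Cr$. This gives
$\Lambda(t)\prec1$ and proves \eqref{lip}.

Interpolation gives $[K_sf]_{1/2}\prec s^{-1/4}\|f\|$. With \eqref{sup} and the second sum in \eqref{tele},
this proves the first bound in \eqref{hol}. For the second bound write $\xi_t=K_s\xi_{t-s}+\xi_sG_{t-s}$ with
$s=\lceil t/2\rceil$, and use $[G_uf]_1\le Cu^{-1/4}[f]_{1/2}$ for $u\ge1$.
\end{proof}

\section{Quenched expectation: the effective noise}\label{S4}

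In this section $d=2$ and the environment is i.i.d.\ on $\Z^2$. The estimates of Section \ref{S3} are local.
They therefore hold here in any box of polynomial size, with $n$ a sufficiently large multiple of the times
involved.

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{Existence.} On stationary fields with summable covariances consider the positive semidefinite form
$\langle Y,Y'\rangle_*=\sum_z\Cov(Y(0),Y'(z))$ and its seminorm $\|\cdot\|_*$. By \eqref{cocycle},
\[
D_{s+t}=D_s+G_sD_t+\xi_sD_t .
\]
On $\Z^2$ the field $G_sD_t$ is a constant plus an average of translates of $D_t$, so
$\|G_sD_t-D_t\|_*=0$. We have $\xi_sD_t\prec[D_t]_{1/2}\prec1$. By locality, up to a negligible error,
$\xi_sD_t(z)$ depends on a tube of area $(s+t)^{3/2+\eps}$. Hence
\[
\|D_{s+t}-D_s-D_t\|_*\le C(s+t)^{4/5}.
\]
Splitting $j$ repeatedly into two almost equal parts gives $\|D_{jt}/(jt)-D_t/t\|_*\le Ct^{-1/5}$ for all $j$.
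Comparing both $D_s/s$ and $D_t/t$ with $D_{st}/(st)$, we see that $D_t/t$ has a limit $D_*$ in the
completed space, and
\begin{equation}\label{rate}
\|D_t/t-D_*\|_*\le Ct^{-1/5}.
\end{equation}
So $\Gamma$ exists and is the Gram matrix of the two components of $D_*$.

\emph{Degeneracy.} If $u\cdot b$ is constant, then $u\cdot D_t$ is deterministic and $u\cdot\Gamma u=0$.
Conversely, assume $u\cdot\Gamma u=0$. By \eqref{rate}, $Y_t=u\cdot D_t/t$ satisfies $\|Y_t\|_*\le Ct^{-1/5}$.
Let $\omega'$ be obtained from $\omega$ by resampling $\omega_0$. With $f(x)=u\cdot x$ define
\[
\Xi_r=\frac12\sum_e(\omega_0'(e)-\omega_0(e))\,K_rf(e),\qquad\mu_s(z)=\sum_xP^x_{\omega'}(X_s=z).
\]
Stationarity gives $\bE\mu_s(z)=1$. By \eqref{lip}, \eqref{cocycle} and \eqref{sup}, we have $\Xi_r\prec1$,
and $\Xi_s-\Xi_r\prec r^{-1/4}$ for $r\le s\le2r$. Taking $n$ of order $r$ shows that $\Xi_r$ converges in
$L^2$. Taking $n$ of order $t$ and summing over dyadic scales gives $\Xi_s-\Xi_r\prec r^{-1/4}$ for all
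$r\le s\le t$.

Telescoping the difference of the semigroups in $\omega'$ and $\omega$ yields
\[
\sum_z\big(Y_t(z,\omega')-Y_t(z,\omega)\big)=\frac1t\sum_{s<t}\mu_s(0)\,\Xi_{t-1-s}.
\]
Multiply by $\Xi_r$ with $r=\lfloor t^{1/20}\rfloor$ and take expectations. The left side becomes
$\langle Y_t,Z_1-Z_2\rangle_*$, where $Z_1$ and $Z_2$ are the stationary fields generated by the functions
$\bE[\Xi_r\mid\omega']$ and $\bE[\Xi_r\mid\omega]$. These are bounded by $Cr$ and have range $Cr$. So the left
side is $O(r^2t^{-1/5})=o(1)$, and therefore
\begin{equation}\label{vanish}
\frac1t\sum_{s<t}\bE\big[\mu_s(0)\,\Xi_r^2\big]\to0 .
\end{equation}

Next, $\mu_s(0)$ is bounded away from zero in probability. To see this, fix a large $R$ and let
$V=\sum_z\mu_s(z)G_R(z,[0,1)^2)$. By stationarity and \eqref{lossless},
\[
\bE|V-1|\le\bE\,|\xi_sG_R|(0,\R^2)\le100R^{-1/8}+o(1)\qquad(s\to\infty).
\]
The weights in $V$ sum to one, and those with $|z|>R^2$ have a sum that vanishes as $R\to\infty$. So with
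probability close to one there is a site $|z|\le R^2$ with $\mu_s(z)\ge1/4$. On this event, ellipticity and
laziness give $\mu_{s+2R^2}(0)\ge c(R)>0$.

It follows from \eqref{vanish} that $\Xi_r\to0$ in probability, and hence in $L^2$. By stationarity
$\bE K_rf(e)-u\cdot e$ does not depend on $e$. Thus $\bE[\Xi_r\mid\omega_0']$ equals
$\frac12\sum_e\omega_0'(e)\,u\cdot e$ plus a constant. Its variance, which is the variance of $u\cdot b$, must
vanish.
\end{proof}

\section{Environment: almost harmonic coordinates on the torus}\label{S5}

We return to $\omega^n$ and fix
\[
\delta=10^{-3},\qquad a=\delta/10,\qquad\eta=a/10,\qquad M=\lfloor n/20\rfloor .
\]
Times of the form $2^jM$ with $j\ge0$ are called \emph{dyadic}. Let $T$ be the dyadic time in
$(n^{2-\eta}/2,n^{2-\eta}]$. The integers in $[\sqrt n,M]$ and the dyadic times up to $T$ are called
\emph{admissible}. We write $\mathcal W_2$ for the quadratic Wasserstein distance.

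\begin{lem}\label{meso}
Outside a negligible event the following hold, uniformly in $x,y\in\Z^d$.
\begin{enumerate}
\item[(a)] For $M\le t\le2T$ and $s\le t$, we have $\|D_s\|\le n^{-\eta/8}\sqrt t$ and
$E^x_{\omega^n}|X_s-x-sv|^2\le Ct$.
\item[(b)] For admissible $t$, the law of $(X_t-x-tv)/\sqrt t$ is within $o(1)$ of that of $\cN$ in
$\mathcal W_2$.
\item[(c)] $\|K_T(x,\cdot)-K_T(y,\cdot)\|_{TV}\le C(|x-y|^2/T)^{1/4}+n^{-1/7}$.
\end{enumerate}
\end{lem}
\begin{proof}
Times up to $M$ are covered by Lemma \ref{gauss}. Let $F=K_MD_M=D_{2M}-D_M$. Then $\|F\|\prec n^\alpha$,
$[F]_{1/2}\prec n^{\alpha-1/4}$, and $\bE F$ is a bounded constant. Up to a negligible error, $F(x)$ depends on
a tube of length $O(n)$ and radius $n^{1/2+\eps}$. Lemma \ref{dep}, applied on the torus, gives
\begin{equation}\label{GF}
\|G_sF-\bE F\|\prec n^\alpha(n/s)^{(d-1)/4},\qquad M/2\le s\le n^2 .
\end{equation}
In particular $\|G_sF\|\prec n^{1/2}s^{-1/4}$ in every dimension.

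For $t$ a multiple of $M$ write $X_t-x-tv=N_t+A_t$, where $A_t=\sum_{i<t/M}D_M(X_{iM})$. Then $(N_{iM})_i$ is a
martingale, and $E^x_{\omega^n}A_t=D_t(x)$. If $g$ has bounded Hessian, then
\[
|E^x_{\omega^n}g(N_M)-Eg(\sqrt M\cN)|\prec M^{3/4}\|\nabla^2g\| .
\]
Indeed, both variables are centred, so we may subtract the affine part of $g$ at $0$. The remainder has
Lipschitz constant $O_\prec(\sqrt M\|\nabla^2g\|)$ on the relevant ball, and \eqref{sup} applies. Replacing the
martingale increments one at a time, we get
\begin{equation}\label{lind}
|E^x_{\omega^n}g(N_t)-Eg(\sqrt t\,\cN)|\prec n^{-1/4}t\,\|\nabla^2g\| .
\end{equation}
Let $\kappa(t)=\sup_x(E^x_{\omega^n}|A_t|^2/t)^{1/2}$. The Markov property gives
$\kappa(2t)^2\le\kappa(t)^2+\kappa(t)\|D_t\|/\sqrt t$, as in \cite{PU}. Hence
\begin{equation}\label{kap}
\kappa(2t)\le\kappa(t)+\|D_t\|/\sqrt t,\qquad\kappa(M)\le\|D_M\|/\sqrt M .
\end{equation}

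Take $\eps=\eta/100$, and work on the event on which all the bounds above hold with the factor $n^\eps$. We
prove by induction that
\begin{equation}\label{ind}
\|D_t\|\le n^{2\eps-1/2}\,t^{3/4}\qquad\text{for dyadic }t\le2T .
\end{equation}
This is true for $t=M$. Assume it up to some $t\le T$, and let $s\le t$ be dyadic. By \eqref{kap},
$\kappa(s)\le Cn^{2\eps-1/2}s^{1/4}$. Since $\|\nabla^jG_sF\|\le Cs^{-j/2}\|G_{s/2}F\|$, \eqref{lind} gives
\[
\|\xi_sG_sF\|\le C\big(\kappa(s)+n^{\eps-1/4}\big)\|G_{s/2}F\|\le Cn^{3\eps}.
\]
From $\xi_{2s}F=K_s\xi_sF+\xi_sG_sF$ and $\|\xi_MF\|\prec1$ we obtain $\|\xi_sF\|\le n^{4\eps}$. As
$s\le n^{2-\eta}$, this implies $\|K_sF\|\le2n^{\eps+1/2}s^{-1/4}$. Now
$D_{2t}=D_M+\sum_{i=0}^{2t/M-2}K_{iM}F$, and $\|K_sF\|$ is non-increasing in $s$. Therefore
\[
\|D_{2t}\|\le\|D_M\|+\|F\|+\sum_{s\le t\text{ dyadic}}\frac sM\,\|K_sF\|\le Cn^{\eps-1/2}t^{3/4},
\]
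which proves \eqref{ind}. In particular $\kappa(t)=o(1)$ for dyadic $t\le2T$. With \eqref{lind}, this gives
weak convergence and convergence of second moments, that is, (b). For (a), write $s$ as a sum of distinct dyadic
times and a remainder less than $M$, and use the triangle inequality.

For (c) we apply Lemma \ref{couple} with $\beta=1/2$, horizon $T/2$ and
$\rho(x,y)=|x-y|1\{|x-y|>n^{1/3}\}$. Choose an admissible $u\in[C_0\rho^2/2,C_0\rho^2]$. Under the maximal
coupling, two Gaussian vectors with covariance $u\Sigma$ and means at distance $\rho$ differ with probability
at most $C\rho/\sqrt u$. By H\"older's inequality and (b), the walks have a coupling with
\begin{equation}\label{contr}
E|X_u-X'_u|^{1/2}\le C(\rho/\sqrt u)^{3/4}u^{1/4}+o(u^{1/4})\le\big(CC_0^{-1/8}+o(1)\big)\rho^{1/2}.
\end{equation}
For large $C_0$ this is the required contraction. Once the distance is at most $n^{1/3}$, \eqref{lip} allows
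us to merge the walks in $M$ more steps, except with probability $n^{-1/7}$.
\end{proof}

The rest of the section proves the following statement.

\begin{prop}\label{coord}
There are random $v_n\in\R^d$, $\Phi_n:\Z^d\to\R^d$ and $\varphi_n\in C^1(\R^d,\R^d)$, with $\varphi_n(0)=0$ and
$\varphi_n-\id$ periodic under $n\Z^d$, such that
\begin{equation}\label{harm}
n\sup_{\Z^d}|K_1\Phi_n-\Phi_n-v_n|+T^{-1/2}\sup_{\Z^d}|\Phi_n-\varphi_n|\to0 .
\end{equation}
Outside the rational case, also $\|\nabla\varphi_n-\Id\|\to0$. These limits are almost sure if $d\ge3$, and in
probability if $d=2$. In the rational case $(\varphi_n(n\,\cdot)/n,\ n(v_n-v))$ converges in distribution to
$(\varphi,c_\infty)$, the first component in the $C^1$ norm.
\end{prop}

\begin{proof}[Proof for $d\ge3$]
Let $s=M\lceil n^{1/6}\rceil$. Telescoping in steps of length $M$ gives
$\|\xi_sF\|\prec(s/M)[F]_{1/2}\prec n^{-1/12}$. With \eqref{GF} this shows $\|K_sF-\bE F\|\prec n^{-1/12}$. Put
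\[
\varphi_n=\id,\qquad v_n=v+\frac{\bE F}M,\qquad\Phi_n=\id+\frac1M\sum_{u=s+M}^{s+2M-1}D_u .
\]
Then $K_1\Phi_n-\Phi_n=v+K_sF/M$. Lemma \ref{meso}(a) and the Borel--Cantelli lemma give \eqref{harm}.
\end{proof}

Now let $d=2$. By Dirichlet's approximation theorem there is a primitive $k=k(n)\in\Z^2$ with
\begin{equation}\label{dir}
|k|\le Cn^{1-a},\qquad|k\cdot v|\le Cn^{-1+a}.
\end{equation}
In the rational case we take the fixed vector $k$ orthogonal to $v$. Otherwise $|k|\to\infty$. We use the notation
\eqref{kw} for this $k$, and put $L=n/q$. On $\R^2/n\Z^2$ the coordinate $x_\perp$ is defined modulo $L$, and its
level sets are closed lines of length $nq$.

\begin{proof}[Proof for $d=2$ and $q>n^a$]
Let $S=Cn^{2-a}$. During one turn along a closed line, the trajectory $s\mapsto sv$ deviates from it by
$O(n|k\cdot v|)=O(n^a)$. So the points $sv$, with integers $0\le s\le S$, are $Cn^{1-a}$-dense in the torus.

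Put $H=K_TD_T$. By \eqref{cocycle}, $K_sH-H=K_{2T}D_s-K_TD_s$. For $s\le S$ this is at most $2\sqrt S$ in norm.
By Lemma \ref{meso}(a) and (c),
\[
|H(x)-H(y)|\le C\sqrt T\big((|x-y|^2/T)^{1/4}+n^{-1/7}\big).
\]
Hence $|K_sH(x)-H(x+sv)|\le C\sqrt T(S/T)^{1/4}$. These three bounds and the density of the points $sv$ show that
the oscillation of $H/T$ is at most
\[
CT^{-1/2}(S/T)^{1/4}\le Cn^{-1+\eta/2-(a-\eta)/4}=o(1/n).
\]
Take $\varphi_n=\id$, $v_n=v+H(0)/T$ and $\Phi_n=\id+T^{-1}\sum_{u=T}^{2T-1}D_u$. Then
$K_1\Phi_n-\Phi_n=v+H/T$, and \eqref{harm} follows.
\end{proof}

It remains to treat $q\le n^a$, which includes the rational case. Note that $|v_\perp|\le Cn^{-1+a}$. Set
\[
m=n^{1-\delta},\qquad J=\lceil n^{3\delta}\rceil,\qquad\ell=\sqrt{Jm}\sim n^{1/2+\delta}.
\]
Let $S$ now be an exponential variable of mean $m$. Let $s=\lceil\lambda S\rceil$, where $\lambda=1+O(1/m)$ is
chosen so that $Es=m$. Averaging over these times only, define
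\[
K=EK_s,\qquad G=EG_S,\qquad\xi=K-G,\qquad D=\xi\,\id=ED_s,\qquad D^\circ=D-\bE D .
\]
The advantage of the exponential time is the exact relation
\begin{equation}\label{res}
G-\Id=mG\mathcal L,\qquad\mathcal L=v\cdot\nabla+\tfrac12\nabla\cdot\Sigma\nabla .
\end{equation}
We have $\xi=E\xi_s+E(G_s-G_S)$ and $|s-S|\le1+CS/m$. So \eqref{sup}, \eqref{hol} and the smoothing property of
$G_{s\wedge S}$ give
\begin{equation}\label{xi}
\begin{gathered}
\|\xi f\|\prec m^{1/4}[f]_1,\qquad\|\xi f\|\prec[f]_{1/2},\qquad[\xi f]_{1/2}\prec m^{-1/4}[f]_{1/2},\\
\|D^\circ\|\prec m^{1/4},\qquad[D^\circ]_{1/2}\prec1 .
\end{gathered}
\end{equation}
For arbitrarily small $\eps>0$ let $\cT=\{tv+u:|t|\le n^\eps m,\ |u|\le n^{2\eps}\sqrt m\}$. Up to negligible
errors, $\xi(x,\cdot)$ is supported on $x+\cT$ and determined by the environment there. Up to factors
$n^{C\eps}$, which we absorb into $\prec$, this tube has area $m^{3/2}$ and transversal width $\sqrt m$. Since
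$D/m=E[(s/m)\,D_s/s]$, locality and \eqref{rate} show that
\[
\Gamma_n:=m^{-2}\sum_{z\in3\cT\cap\Z^2}\Cov(D(0),D(z))\to\Gamma .
\]

We now define the effective drift. Let $h$ be the density of the transversal displacement under $G^J$. It is a
mixture of Gaussian densities with mean $tv_\perp$ and variance $\sigma^2t$, where $t$ has a Gamma law
concentrated near $\ell^2$. Thus $\|h\|\le C/\ell$ and $\|h'\|\le C/\ell^2$, and $h$ is negligible outside
$|u|\le n^\eps\ell\ll L$. Periodizing $h$ with period $L$, put
\[
B(y)=\frac1{mnq}\int_{\R^2/n\Z^2}h(x_\perp-y)D^\circ(x)\,dx,\qquad W_n(y)=\int_0^yB(u)\,du .
\]

\begin{lem}\label{Bl}
The difference $G^JD^\circ(x)-mB(x_\perp)$ is negligible, and $\|B\|\prec(n\ell)^{-1/2}$. For $|u|\le L/2$,
\begin{align}
\bE[D^\circ(x)B(x_\perp-u)^T]&=\frac m{nq}\,\Gamma_n\,h(u)+O_\prec\Big(\frac{m^{3/2}}{n\ell^2}\Big),\label{DB}\\
\bE[B(y)B(y+u)^T]&=\frac1{nq}\,\Gamma_n\int h(r)h(r-u)\,dr+O_\prec\Big(\frac{m^{1/2}}{n\ell^2}\Big).\label{BB}
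\end{align}
\end{lem}
\begin{proof}
At the frequency $\theta\in(2\pi/n)\Z^2$, the operator $G^J$ has the multiplier
$(1-im\,\theta\cdot v+m\,\theta\cdot\Sigma\theta/2)^{-J}$. The frequencies parallel to $k$ contribute exactly
$mB(x_\perp)$. The multipliers with $|\theta|\ge m^{-1/2}$ have a negligible sum. If $|\theta|<m^{-1/2}$ and
$\theta$ is not parallel to $k$, then its component orthogonal to $k$ is at least $2\pi/(nq)$. Hence
$m|\theta\cdot v|\ge cn^{-\delta-a}$, and the multiplier is at most $(1+cn^{-2\delta-2a})^{-J/2}$ in modulus.
This is negligible as well.

In the average defining $mB$, a translate of $3\cT$ has weight $O_\prec(m^{3/2}/(n\ell))$. Lemma \ref{dep} gives
$mB\prec m^{1/4}m^{3/4}(n\ell)^{-1/2}$. In \eqref{DB} only the points of $x+3\cT$ contribute. On this set we may
replace $h$ by $h(u)$, with an error $O_\prec(\sqrt m/\ell^2)$, and the covariance of $D^\circ$ is
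$O_\prec(\sqrt m)$. This proves \eqref{DB}. Integrating \eqref{DB} gives \eqref{BB}.
\end{proof}

Consider the cell problem for an $L$-periodic $\psi:\R\to\R^2$ with $\psi(0)=0$ and a vector $c_n\in\R^2$:
\begin{equation}\label{ode}
\tfrac12\sigma^2\psi''+v_\perp\psi'+B+B_\perp\psi'=c_n .
\end{equation}

\begin{lem}\label{cell}
The problems \eqref{ode} and \eqref{limcell} have unique solutions, and $1+p_\perp>0$. In the rational case
$(\psi'(n\,\cdot),nc_n)\to(p,c_\infty)$ in distribution, the first component uniformly. If $q\to\infty$, then
$\|\psi'\|+n^{1-a}|c_n|\to0$ in probability.
\end{lem}
\begin{proof}
Let $U_n=2W_{n,\perp}/\sigma^2$ and $I_n(y)=(2/\sigma^2)\int_0^ye^{U_n}dW_n$, for $0\le y\le L$.

\emph{Step 1: convergence of the data.} We claim that $(U_n,I_n)(n\,\cdot)$ converges in distribution to
$(U,(2/\sigma^2)\int_0^\cdot e^U\circ dW)$ in the rational case, and that $(U_n,I_n)\to0$ uniformly in
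probability if $q\to\infty$. We use Gordin's martingale approximation \cite{Go}.

After a negligible modification, $B(y)$ is centred and depends only on the sites with
$|z_\perp-y|\le\ell'$ modulo $L$, where $\ell'=n^\eps\ell$. Let $\mathcal F_y$ be generated by the sites with
$z_\perp\in[-\ell',y+\ell']$. For $0\le y\le L-6\ell'$ put
\[
R(y)=\int_y^{y+3\ell'}\bE[B(u)\mid\mathcal F_y]\,du,\qquad N(y)=W_n(y)+R(y).
\]
Then $N$ is a martingale. Both $R$ and the increments of $N$ over an interval of length $\ell'$ are
$O_\prec(\sqrt{\ell/n})$, and they depend only on the sites within transversal distance $C\ell'$. So the
quadratic variation of $N$ is a sum of $O(L/\ell')$ finitely dependent terms, each $O_\prec(\ell/n)$ in $L^2$.
Its variance tends to zero. Computing its mean from \eqref{BB}, we find
\[
[N]_y=\frac y{nq}\,\Gamma+o(1)\quad\text{in }L^1 .
\]
Integration by parts gives
\[
\int_0^ye^{U_n}dW_n=\int_0^ye^{U_n}dN-\big[e^{U_n}R\big]_0^y+\frac2{\sigma^2}\int_0^ye^{U_n}B_\perp R\,du .
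\]
We have $B_\perp R\prec1/n$. The integral in \eqref{BB} is an even probability density in $u$, so
$\bE[B_\perp R]=\Gamma w/(2nq)+o(1/n)$. Divide $[0,L]$ into $n^{1/10}$ equal intervals. By Lemma \ref{dep}, on
each of them $U_n$ oscillates by $O_\prec(n^{-1/20})$, and the integral of $B_\perp R-\bE[B_\perp R]$ is
$O_\prec(\sqrt{\ell/n})$. Hence, on the event that $U_n$ is bounded, $B_\perp R$ may be replaced by
$\Gamma w/(2nq)$ in the last term. This is the Stratonovich correction.

In the rational case the claim now follows from the martingale invariance principle \cite[Theorem 7.1.4]{EK}
and the convergence of stochastic integrals against $L^2$-bounded martingales \cite[Theorem 2.2]{KP}. If
$q\to\infty$, then $L/(nq)=q^{-2}\to0$, and all terms vanish. The omitted interval of length $6\ell'$
contributes $o(1)$.

\emph{Step 2: the linear problem.} Put $\mu=2v_\perp/\sigma^2$ and $P=e^{U_n}\psi'+I_n$. Then \eqref{ode} reads
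\begin{equation}\label{Peq}
P'=\frac2{\sigma^2}\,c_ne^{U_n}+\mu(I_n-P),\qquad\psi'(0)=\psi'(L),\qquad\int_0^L\psi'=0 .
\end{equation}
For each component these are two linear conditions on the two unknowns $\psi'(0)$ and $c_n$. They make sense for
arbitrary continuous data $(U_n,I_n)$ vanishing at $0$, and \eqref{limcell} has the same form with $\mu=0$.

If $g$ solves the homogeneous equation, then $e^{U_n(y)+\mu y}g(y)$ is constant or strictly monotone. Together
with $g(0)=g(L)$, this forces $g$ to vanish identically or to have a strict sign. Hence the linear system is
non-singular, and its solution depends continuously on the data. The function $1+p_\perp$ is a periodic
homogeneous solution of mean one, so it is positive. The rational case now follows from Step 1.

Let $q\to\infty$ and $\epsilon=\|U_n\|+\|I_n\|$. If $|\mu|L\le1$, continuity and compactness show that
$\|\psi'\|+L|c_n|\to0$ as $\epsilon\to0$. If $\mu L>1$, write $c_n=v_\perp\gamma$. Then \eqref{Peq} gives
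\[
P(y)-\gamma=e^{-\mu y}(P(0)-\gamma)+O(\epsilon(1+|\gamma|)),\qquad P(L)-P(0)=O(\epsilon(1+|P(0)|)).
\]
Therefore $\psi'=\gamma+O(\epsilon(1+|\gamma|))$. Since $\psi'$ has mean zero, $|\gamma|+\|\psi'\|=O(\epsilon)$. If
$\mu L<-1$, we integrate backwards from $L$ instead.
\end{proof}

Put $\varphi_n(x)=x+\psi(x_\perp)$ and $v_n=v+c_n$. By Lemma \ref{cell}, the event
\[
\mathcal A=\{\|\psi'\|+n^{1-a}|c_n|\le\ln n\}
\]
has probability tending to one. The next lemma therefore completes the proof of Proposition \ref{coord}.

\begin{lem}\label{main}
On $\mathcal A$ there is $\Phi_n$ with $\Phi_n-\varphi_n\prec n^{3/5}$ and
$K_1\Phi_n-\Phi_n-v_n\prec n^{-1-\delta/4}$, uniformly on $\Z^2$.
\end{lem}
\begin{proof}
For a vector field $V$ write $V^\varphi=(V\cdot\nabla)\varphi_n=V+V_\perp\psi'$. Write $f\approx g$ if
$f-g\prec n^{-5\delta/4}=m\,n^{-1-\delta/4}$ uniformly on $\Z^2$. On $\mathcal A$, equation \eqref{ode} gives
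$\|\psi''\|\prec(n\ell)^{-1/2}$ and $\mathcal L\varphi_n=v_n-B^\varphi$.

\emph{Step 1: removing the linear terms.} Let
\[
\chi=\sum_{j=0}^JG^jD^\circ,\qquad\Psi=\sum_{j=0}^JG^j\big((D^\circ)^\varphi\big),\qquad
\Theta=(K-\Id)(\varphi_n+\Psi)-mv_n .
\]
On $x+\cT$, the difference between $\varphi_n$ and its tangent map at $x$ has Lipschitz constant
$O_\prec(\sqrt m\|\psi''\|)$. So $\xi\varphi_n-D^\varphi\prec m^{3/4}(n\ell)^{-1/2}$, that is,
$\xi\varphi_n\approx D^\varphi$. Put $\bar D=\bE D(0)$. By \eqref{res} and Lemma \ref{Bl},
\begin{equation}\label{Th}
\Theta\approx\bar D^\varphi+\xi\Psi+G\big[G^J((D^\circ)^\varphi)-(G^JD^\circ)^\varphi\big].
\end{equation}

Fix $x$ and let $g(x')=D^\circ_\perp(x')(\psi'(x'_\perp)-\psi'(x_\perp))$. At the point $x$, the difference
$\xi\Psi-(\xi\chi)^\varphi$ equals $\sum_{j\le J}\xi G^jg$, and the square bracket in \eqref{Th} equals $G^Jg$.
Only the strip $|x'_\perp-x_\perp|\le n^\eps\ell$ matters. On this strip
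$[g]_{1/2}\prec\ell\|\psi''\|\prec\sqrt{\ell/n}$. Thus $\xi\Psi\approx(\xi\chi)^\varphi$. Integrating
\eqref{ode}, with $V=W_n(x'_\perp)-W_n(x_\perp)$, we also have
\[
\psi'(x'_\perp)-\psi'(x_\perp)=-\frac2{\sigma^2}\big(V+V_\perp\psi'(x_\perp)\big)+O_\prec(\ell n^{-1+a}).
\]
So the square bracket equals $Y^\varphi+O_\prec(n^{-1/5})$, where
\[
Y(x)=-\frac2{\sigma^2}\int G^J(x,dx')\,D^\circ_\perp(x')\big(W_n(x'_\perp)-W_n(x_\perp)\big),\qquad
\|Y\|\prec m^{1/4}\sqrt{\ell/n}\le n^\delta .
\]
Moreover $G(Y^\varphi)-(GY)^\varphi\prec\|Y\|\sqrt m\,\|\psi''\|\prec n^{-1/5}$. Altogether
\[
\Theta\approx Z^\varphi,\qquad Z=\bar D+\xi\chi+GY .
\]

\emph{Step 2: averaging.} The field $Z$ does not involve $\psi$. It is periodic, and its law is invariant under
lattice shifts. By \eqref{xi}, $\|Z\|\prec n^{3\delta}$ and $[Z]_{1/2}\prec n^{-1/4+4\delta}$. In particular the
$\Z^2$-periodic function $\bE Z$ is within $O_\prec(n^{-1/4+4\delta})$ of its spatial average $\bar Z$. Up to a
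negligible error, $Z(x)$ depends only on the sites within transversal distance $n^\eps\ell$ of $x$.

Let $t=M\lceil n^{1/5}\rceil$. We use in turn Lemma \ref{meso}(a), telescoping in steps of length $M$, and Lemma
\ref{dep}:
\begin{gather*}
K_t(Z^\varphi)-(K_tZ)^\varphi\prec\|Z\|\sqrt t\,\|\psi''\|,\qquad K_tZ-G_tZ\prec n^{1/5}[Z]_{1/2},\\
G_t(Z-\bE Z)\prec n^{3\delta}(\ell/\sqrt t)^{1/2}.
\end{gather*}
All three bounds are $O_\prec(n^{-1/20+4\delta})$. Hence $K_t\Theta\approx\bar Z^\varphi$. The next three steps
show that $\bar Z\approx0$.

\emph{Step 3: the mean of $Y$.} Let $\zeta$ have density $h$. Averaging over $x$ is the same as averaging over
$x'$. So by \eqref{DB}, the spatial average of $\bE Y$, and hence of $\bE GY$, equals
\[
-\frac{2m}{\sigma^2nq}\,\Gamma_nw\;E\!\int_0^\zeta h(u)\,du+O_\prec\Big(\frac{m^{3/2}}{n\ell}\Big).
\]
The expectation is $\frac12-P(\zeta\le0)=O(\ell|v_\perp|)$, and the error term is $O_\prec(n^{-5\delta/2})$. Both
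contributions are $\approx0$. It remains to show that $\bar D+\bE\,\xi\chi(0)\approx0$.

\emph{Step 4: the same quantity in the plane.} In this step the environment is i.i.d.\ on $\Z^2$, where
\eqref{xi} holds in boxes of polynomial size. Put $z_j=\bE\,\xi G^jD^\circ(0)$. For $N\le2J$,
\[
K^ND^\circ=G^ND^\circ+\sum_{j<N}K^{N-1-j}\,\xi G^jD^\circ .
\]
Since $[\xi G^jD^\circ]_{1/2}\prec m^{-1/4}$, replacing $K^{N-1-j}$ by $G^{N-1-j}$ costs $O_\prec(Jm^{-1/4})$ per
term. For the same reason, the periodic function $\bE\,\xi G^jD^\circ$ equals $z_j+O_\prec(m^{-1/4})$. For
$J<j\le2J$ the number $z_j$ is negligible, because $G^j$ carries the mass far beyond $3\cT$. Thus
\[
\bE K^ND(0)=\bar D+\sum_{j\le J}z_j+O_\prec(J^2m^{-1/4}),\qquad J<N\le2J .
\]
On the other hand,
\[
\sum_{N=J+1}^{2J}K^ND=K^{2J+1}\id-K^{J+1}\id-Jmv,
\]
and the expectation of this at $0$ is bounded, by Lemma \ref{ann}(b). So in the plane
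$\bar D+\bE\,\xi\chi(0)\prec J^{-1}+J^2m^{-1/4}$, which is $\approx0$.

\emph{Step 5: returns around the torus.} Let $g_r$ be the density of $\sqrt r\,\cN$. We have
$\chi(x')=D^\circ(x')+\int Q(x''-x')D^\circ(x'')\,dx''$, where
\[
Q(\zeta)=\frac1m\int_0^\infty\varpi(r)\,g_r(\zeta-rv)\,dr,\qquad\varpi(r)=P(\mathrm{Poisson}(r/m)<J).
\]
The field $D^\circ$ is centred. By locality, only points $x''\in3\cT+nz$ with $z\in\Z^2$ contribute to
$\bE\,\xi\chi(0)$. Up to negligible errors, the term $D^\circ(x')$ and the term $z=0$ together give the value
in the plane, and $\bar D$ is also the same as in the plane. Terms with $k\cdot z\ne0$ are negligible because
$L\gg\ell$. So are the terms with $z\cdot v<0$ or $n|z|>C\ell^2$.

For the other terms, $R=n|z|$ is a positive multiple of $nq$, and $\zeta=x''-x'$ lies within $O_\prec(\sqrt m)$
of the line $\R v$. Choose linear coordinates in which $\Sigma=\Id$ and $v=(v_1,0)$. Only times $r$ of order $R$
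matter, and $\int g_r(\zeta-rv)\,dr\prec R^{-1/2}$. Differentiation in $\zeta_2$ produces the factor
$|\zeta_2|/r\prec\sqrt m/R$. For the other derivative we use
\[
v_1\,\partial_1g_r(\zeta-rv)=\tfrac12\Delta g_r(\zeta-rv)-\frac d{dr}\,g_r(\zeta-rv)
\]
and integrate by parts. As $|\varpi'|\le1/m$, this produces a factor $O_\prec(1/R+1/m)$, which is also
$O_\prec(\sqrt m/R)$. Hence $|\nabla Q(\zeta)|\prec m^{-1/2}R^{-3/2}$.

The part of $\chi$ that comes from $3\cT+nz$ therefore has Lipschitz constant
$O_\prec(m^{3/2}m^{1/4}m^{-1/2}R^{-3/2})$ on $\cT$. By \eqref{xi}, it contributes $O_\prec((m/R)^{3/2})$ to
$\xi\chi(0)$. The sum over $R$ is $O_\prec(n^{-3\delta/2})$. This proves $\bar Z\approx0$.

\emph{Step 6: conclusion.} We have shown that $K_t\Theta\approx0$. The Markov operator
$\bar K=m^{-1}E\sum_{u<s}K_u$ satisfies $m(K_1-\Id)\bar K=K-\Id$. Let $\Phi_n$ be $K_t\bar K(\varphi_n+\Psi)$
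minus a constant. Then
\[
K_1\Phi_n-\Phi_n-v_n=K_t\Theta/m\prec n^{-1-\delta/4}.
\]
We have $\|\Psi\|\prec Jm^{1/4}$. By Lemma \ref{meso}(a), $K_u\varphi_n-\varphi_n-uv\prec\sqrt t$ for $u\le2t$. So
the constant can be chosen such that $\Phi_n-\varphi_n\prec n^{3/5}$.
\end{proof}

\section{Cutoff and mixing times}\label{S6}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T3}]
We may fix a deterministic sequence of periodic environments along which the conclusions of Lemmas \ref{reg}
and \ref{meso} and all the convergences in Proposition \ref{coord} hold. For $d\ge3$ this is justified by the
Borel--Cantelli lemma, and for $d=2$ by Skorokhod's representation theorem.

In the rational case put $\tilde v_n=v$. Otherwise put $\tilde v_n=v_n$, $\varphi=\id$ and $c_\infty=0$, so that the
limit diffusion is Brownian motion with covariance $\Sigma$. In both cases
$\varphi_n(n\,\cdot)/n\to\varphi$ in $C^1$ and $n(v_n-\tilde v_n)\to c_\infty$. Also, $\varphi$ commutes with
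translations along $v$ and along $\tilde v_n$. Let $P_t$ be the semigroup of the limit diffusion on $\T$, and let
$\mathsf A=\nabla\varphi\,\Sigma\,\nabla\varphi^T$.

\emph{Step 1: convergence of the walk.} For the walk started at $x$, \eqref{harm} shows that
$\Phi_n(X_T)-\Phi_n(x)-Tv_n$ has mean $o(T/n)$. By \eqref{harm} and Lemma \ref{meso}(b),
\[
\Phi_n(X_T)=\varphi_n(x+Tv)+\nabla\varphi(x/n)(X_T-x-Tv)+o(\sqrt T)\quad\text{in }L^2 .
\]
So the centred increment, divided by $\sqrt T$, is within $o(1)$ in $\mathcal W_2$ of the centred Gaussian law with
covariance $\mathsf A(x/n)$. All this is uniform in $x$. Furthermore
\[
\frac{\Phi_n(X_{jT})-jT\tilde v_n}n=\varphi\Big(\frac{X_{jT}-jT\tilde v_n}n\Big)+o(1).
\]
We apply the diffusion approximation theorem \cite[Theorem 7.4.1]{EK} to the left side. If $x_n/n\to x$, and
$t_n$ is a multiple of $T$ with $t_n/n^2\to t$, we obtain for the walk started at $x_n$ that
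\begin{equation}\label{weak}
(X_{t_n}-t_n\tilde v_n)/n\bmod\Z^d\ \text{ converges in law to }P_t(x,\cdot).
\end{equation}

\emph{Step 2: equicontinuity in total variation.} We extend \eqref{contr} beyond time $T$. Let
$\rho=|x-y|=o(n)$ with $C_0\rho^2\ge T$, and let $u\in[C_0\rho^2/2,C_0\rho^2]$ be a multiple of $T$. With
probability tending to one, $\mathsf A(X_{jT}/n)=\mathsf A(x/n)+o(1)$ for all $jT\le u$. By Step 1 and the
martingale central limit theorem, $(\Phi_n(X_u)-\Phi_n(x)-uv_n)/\sqrt u$ is within $o(1)$ in $\mathcal W_2$ of the
centred Gaussian law with covariance $\mathsf A(x/n)$. If $u/T$ stays bounded, this follows directly from Step 1.
The same holds for the walk from $y$, with the same covariance.

The maps $\Phi_n$ are uniformly bi-Lipschitz, up to an additive error $o(\sqrt T)$. So the Gaussian coupling
gives \eqref{contr} again, with $C$ depending on $\varphi$. Fix $C_0$ accordingly. The sequence $\rho=o(n)$ was
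arbitrary. Hence there is $t_*>0$ such that, for large $n$, the contraction holds whenever
$\rho>n^{1/3}$ and $C_0\rho^2\le t_*n^2$. As in Lemma \ref{meso}(c), we conclude that for $0<t\le t_*$ and $r>0$,
\begin{equation}\label{equi}
\limsup_{n\to\infty}\ \sup_{|x-y|\le rn}\|K_{tn^2}(x,\cdot)-K_{tn^2}(y,\cdot)\|_{TV}\le C(r^2/t)^{1/4}.
\end{equation}

\emph{Step 3: the limit diffusion.} Total variation is lower semicontinuous under weak convergence. By
\eqref{weak} and \eqref{equi}, the functions $P_sf$ with $\|f\|\le1$ are therefore equicontinuous, for each $s>0$.
Since $P_t=P_{t-s}P_s$ and $P_{t-s}(x,\cdot)$ is weakly continuous in $(t,x)$, the map
$(t,x)\mapsto P_t(x,\cdot)$ is continuous in total variation for $t>0$.

A uniformly elliptic diffusion charges every open set at every positive time. With equicontinuity and
compactness, this gives $\max_{x,y}\|P_t(x,\cdot)-P_t(y,\cdot)\|_{TV}<1$. Hence there is a unique invariant law
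$\pi$. The function $d_\infty$ is continuous, less than one, strictly decreasing as long as it is positive, and
tends to zero. By uniqueness, $\pi$ is invariant under translations along $v$ and along $\tilde v_n$. So it has no
atoms, and $d_\infty(t)\to1$ as $t\downarrow0$. Thus $t_\infty(\eps)\in(0,\infty)$ is well defined and strictly
decreasing in $\eps$.

\emph{Step 4: convergence of $\bar\pi_n$ and $d_n$.} Let $\pi'$ be a limit point of $\bar\pi_n$. By stationarity
and \eqref{weak}, $\pi'$ is the image of $\pi'P_t$ under a translation that preserves $\pi$. Hence
$\|\pi'-\pi\|_{TV}\le d_\infty(t)$ for every $t$, and so $\bar\pi_n\to\pi$. The translates of $\bar\pi_n$ by
$-t_n\tilde v_n/n$ converge to $\pi$ as well.

Lower semicontinuity now gives $\liminf_nd_n(t_n)\ge d_\infty(t)$. Conversely, let $x_n/n\to x$. By weak
convergence, the walk from $x_n$ and a stationary walk can be coupled to be within distance $o(n)$ on the torus
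at time $t_n$, with probability at least $1-d_\infty(t)-o(1)$. On this event, by \eqref{equi}, they can be merged in
$sn^2$ further steps with probability $1-o(1)$, for any $s>0$. By compactness,
$\limsup_nd_n(t_n+sn^2)\le d_\infty(t)$. Since $d_n$ is monotone and $d_\infty$ is continuous,
$d_n(tn^2)\to d_\infty(t)$ for all $t>0$. Strict monotonicity of $d_\infty$ gives
$\tmix(n,\eps)/n^2\to t_\infty(\eps)$.

\emph{Step 5: the remaining assertions in the rational case.} The measure $\pi$ is invariant under translations
along $v$, so it is determined by the law of $x_\perp$. The transversal coordinate is an autonomous diffusion,
defined by $p_\perp$ and $c_{\infty,\perp}$. Since $\int_0^ye^U\circ dU=e^{U(y)}-1$, these depend only on $U$, and
they do so continuously in the uniform norm. The same is then true of the law of this diffusion
\cite[Theorem 11.1.4]{SV}. For smooth $U$ its generator is $\frac12\sigma^2(\partial^2+U'\partial)$, and
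\eqref{dens} is invariant by direct differentiation. Approximation proves \eqref{dens} in general.

Since $v_\perp=0$, the variable $b_\perp$ is a.s.\ constant only if it vanishes. By Theorem \ref{T2}, $U=0$ if $b$
is a.s.\ parallel to $v$, and otherwise $U$ is a non-degenerate Brownian motion. Suppose the latter. The function
\eqref{dens} is $e^U$ times a positive $C^1$ function, so it is a.s.\ not constant.

Finally, fix $t$ and consider $U(y)=A(\cos4\pi qy-1)$. If $A$ is large, the transversal diffusion started at
either of the two maxima stays within $1/(8q)$ of it until time $t$, with probability more than $0.9$. The same
holds for all $U$ in a uniform neighbourhood, and this neighbourhood has positive Wiener measure. On it
$d_\infty(t)\ge0.4$. Hence $t_\infty(1/4)>t$ with positive probability.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Tightness follows from $0<t_\infty(\eps)<\infty$, and the criterion for uniformity follows from Step 5. The ratio
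$\tmix(n,1/4)/\tmix(n,3/4)$ converges in distribution to $t_\infty(1/4)/t_\infty(3/4)$, which is a.s.\ larger
than one. If there were a cutoff for a set of environments of positive measure, this limit would have an atom
at one.
\end{proof}

\end{document}
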